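\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\m}{\mathfrak m}
\newcommand{\Si}{\mathfrak S}
\newcommand{\Ai}{\mathfrak A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\zT}{\mathsf T}
\newcommand{\ttx}{\mathtt x}
\newcommand{\bi}{\boldsymbol i}
\newcommand{\bc}{\boldsymbol c}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
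\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\0}{{\bar0}}
\newcommand{\1}{{\bar1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[RoCK blocks of double covers in characteristic two]{Imaginary Schur--Weyl duality and RoCK blocks of double covers in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a local description of the $2$-blocks of the double covers of symmetric and alternating groups. A RoCK $2$-block of a double cover of a symmetric group, of any weight $d\ge1$, is Morita equivalent to an algebra obtained from a $q$-Schur algebra of degree $d$ by adjoining one Clifford generator subject to three relations. The quantum parameter $q$ is the central involution $z$ of the double cover. Every $2$-block of positive weight is derived equivalent to one of these algebras, and there are parallel results for alternating groups. For odd primes a local description is due to Kleshchev, so this settles the remaining prime. The main step is an imaginary Schur--Weyl duality in which the symmetric group is replaced by its Hecke algebra with parameter $z$.
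\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Turner \cite{T} conjectured, and Evseev and Kleshchev \cite{EK2} proved, that a RoCK block of a symmetric group is Morita equivalent to a \emph{Turner double}. This is a `local' object which depends only on the characteristic and the weight. Together with the theorem of Chuang and Rouquier \cite{CR}, this describes all blocks of symmetric groups up to derived equivalence, including those with non-abelian defect groups.

For the double covers in odd characteristic $p$, the same programme has recently been completed. Kang, Kashiwara and Tsuchioka \cite{KKT} connected spin blocks to quiver Hecke superalgebras. The derived equivalences were constructed in \cite{ELV,BK2}, and RoCK blocks of abelian defect were described in \cite{KL}. Kleshchev then established an imaginary Schur--Weyl duality \cite{K1} and used it to describe RoCK blocks of arbitrary defect \cite{K2}.

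All of this requires $p$ to be odd. For $p=2$ the central involution $z$ is unipotent, spin and non-spin characters lie in the same blocks, and Clifford algebras are not semisimple. In this paper we obtain the local description for $p=2$. Its distinctive feature is that \emph{$z$ becomes a quantum parameter}. There is a numerical hint of this in Fayers's work \cite{F} on spin characters in characteristic $2$, where the $q$-Schur algebra at $q=-1$ appears.

\subsection{Blocks of double covers}
Let $\F$ be a field of characteristic $2$ containing $\F_4$, and put
\[
R:=\F[z]/(z^2-1),\qquad \eps:=1+z.
\]
Fix $\theta\in\{1,z\}$. The double cover $\tilde\Si_n$ is generated by a central involution $z$ and $t_1,\dots,t_{n-1}$ subject to
\begin{equation}\label{EGroup}
t_r^2=\theta,\qquad t_rt_{r+1}t_r=t_{r+1}t_rt_{r+1},\qquad t_rt_s=zt_st_r\quad(|r-s|>1).
\end{equation}
The two values of $\theta$ give the two covers. With all $t_r$ odd, $\F\tilde\Si_n$ is an $R$-superalgebra. Its even part is $\F\tilde\Ai_n$, where $\tilde\Ai_n$ is the double cover of the alternating group.

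The blocks of $\F\tilde\Si_n$ are the lifts of those of $\F\Si_n$. We write $\cB^{m,d}$ for the block with $2$-core $\rho_m=(m,m-1,\dots,1)$ and weight $d$. It is \emph{RoCK} if $m\ge d-1$. For $d\ge1$ the even part $\cB^{m,d}_\0$ is a block of $\F\tilde\Ai_n$, see \cite[6.1.46]{JK}. The blocks of weight $0$ are matrix algebras over $R$, so we assume $d\ge1$ in the main results.

\subsection{The algebra $\zT(d)$}\label{SSLocal}
Let $H_d$ be the Hecke algebra of $\Si_d$ over $R$ \emph{with parameter $q=z$}. Its generators $T_1,\dots,T_{d-1}$ satisfy the braid relations and $T_r^2=\eps T_r+z$. Let $\Lambda$ be the set of compositions of $d$ with $d$ non-negative parts, let $\om:=(1^d)$, and put $\ttx_\la:=\sum_{w\in\Si_\la}T_w$. The $q$-Schur algebra \cite{DJ} is
\[
S=S_z(d,d):=\End_{H_d}\Big(\bigoplus_{\la\in\Lambda}\ttx_\la H_d\Big).
\]
It is $R$-free, and $S/\eps S$ is the classical Schur algebra. Let $\xi_\la\in S$ be the projection onto $\ttx_\la H_d$. For $1\le j\le d$ put
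\[
\xi^{(j)}:=\sum_{\la_1=\dots=\la_j=1}\xi_\la .
\]
Inducing homomorphisms from the Hecke algebra generated by $T_{j+1},\dots,T_{d-1}$ gives a Levi subalgebra $L_j\cong S_z(d-j,d-j)$ of $\xi^{(j)}S\xi^{(j)}$. For $d\ge2$, left multiplication by $T_1$ defines a unit $T$ of $\xi^{(2)}S\xi^{(2)}$.

Let $\kk:=R[\tau]$ with $\deg\tau=2$. We define $\zT(d)$ to be the graded $\kk$-algebra generated by $S$, in degree $0$, and one element $c=\xi^{(1)}c\,\xi^{(1)}$ of degree $1$, subject to
\begin{gather}
cs=sc\qquad(s\in L_1),\tag{T1}\\
c^2=\tau\,\xi^{(1)},\tag{T2}\\
c\,(TcT^{-1})=z\,(TcT^{-1})\,c\qquad(\text{if }d\ge2).\tag{T3}
\end{gather}
Our local algebras are the superalgebra $\zT_\theta(d):=\zT(d)/(\tau-\theta)$, with parity given by degree modulo $2$, and
\[
\zT^\natural_\theta(d):=\begin{pmatrix}\zT_\theta(d)_\0&\zT_\theta(d)_\1\\ \zT_\theta(d)_\1&\zT_\theta(d)_\0\end{pmatrix}.
\]

\subsection{Statements of the main results}

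\begin{Main}\label{TA}
Let $\cB^{m,d}$ be a RoCK block with $d\ge1$. Then $\cB^{m,d}$ is Morita superequivalent to $\zT_\theta(d)$, and $\cB^{m,d}_\0$ is Morita equivalent to $\zT^\natural_\theta(d)$.
\end{Main}

\begin{Main}\label{TB}
Let $m\ge0$ and $d\ge1$ be arbitrary. Then $\cB^{m,d}$ is derived equivalent to $\zT_\theta(d)$, and $\cB^{m,d}_\0$ is derived equivalent to $\zT^\natural_\theta(d)$.
\end{Main}

Theorem~\ref{TA} is proved in \S\ref{SSProofs} and Theorem~\ref{TB} in Section~\ref{SDer}. The next result describes the local algebra. Put
\[
\mathsf r_j:=\binom{d^2+j-1}{j}\binom{d^2+d-j-1}{d-j}\quad(0\le j\le d),\qquad \mathsf r_j:=0\quad(j>d).
\]

\begin{Main}\label{TC}
Let $d\ge1$.
\begin{enumerate}
\item[(i)] $\zT(d)$ is a graded free $\kk$-module with $\mathsf r_j$ basis elements of degree $j$. The quotient $\zT(d)/(\eps,\tau)$ is the Turner double for $p=2$ and weight $d$.
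\item[(ii)] $\zT(d)^0=S_z(d,d)$.
\item[(iii)] $\xi_\om\zT(d)\xi_\om$ is the $\kk$-algebra generated by $H_d$ and $c_1,\dots,c_d$ subject to the Hecke--Clifford relations
\begin{equation}\label{EHC}
\begin{gathered}
c_r^2=\tau,\qquad c_rc_s=zc_sc_r\quad(r\ne s),\\
T_rc_r=c_{r+1}T_r,\qquad T_rc_s=c_sT_r\quad(s\ne r,r+1).
\end{gathered}
\end{equation}
\end{enumerate}
\end{Main}

Theorem~\ref{TC} is proved in \S\ref{SSProofs}. For example, $\zT_\theta(1)=R[c]/(c^2-\theta)$ is the group algebra of $C_2\times C_2$ or $C_4$. The algebra $\zT_\theta(2)$ has Cartan matrix $\left(\begin{smallmatrix}16&8\\8&6\end{smallmatrix}\right)$, as does the principal block of $\tilde\Si_5$. All results are over a field; we do not prove versions over a discrete valuation ring.

\subsection{Contents of the paper}
The core of the paper is Section~\ref{SRoCK}. There we truncate a RoCK block of a graded quiver Hecke algebra over $\kk$ by Gelfand--Graev idempotents, and regrade. We identify the degree zero component of the result with $S_z(d,d)$ (Theorem~\ref{TSW}), and then the whole algebra with $\zT(d)$ (Theorem~\ref{TMain}). These are the counterparts of \cite[Theorem H]{K1} and \cite[Theorem C]{K2}.

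To apply this to groups we need to present $\F\tilde\Si_n$ as a specialization of an algebra with \emph{homogeneous polynomial} relations. This is done in Section~\ref{SIso}, after the preliminaries of Section~\ref{SPre}.

Several ideas are borrowed. The use of Gelfand--Graev idempotents and regrading follows \cite{EK2,K1}, and we use the main theorem of \cite{EK2} as an input. The method of intertwiners comes from \cite{BK1,R,KKT}, and a formal parameter $z$ with $z^2=1$ appears in the covering theory of \cite{HW}. The relations \eqref{EHC} are modelled on \cite{O}. Related presentations of generalized Schur algebras by webs are given in \cite{DKMZ}. Hecke algebras also occur in imaginary Schur--Weyl duality for ordinary quiver Hecke algebras with non-standard parameters \cite{M}.

\section{Background and generalities}\label{SPre}

\subsection{General conventions}
We constantly use $\eps^2=0$, $z\eps=\eps$ and $z+\eps=1$. The symbol $\doteq$ denotes equality up to a power of $z$. Let $\m:=(\eps,\tau)\subset\kk$. A bar denotes reduction modulo $\m$ for $\kk$-modules, and modulo $\eps$ for $R$-modules.

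All our graded $\kk$-modules are bounded below, so Nakayama's Lemma applies to them, as it does to all $R$-modules. In particular, a map to a free module whose reduction is bijective is itself bijective. A map between free $R$-modules whose reduction is injective is itself injective.

\subsection{Quiver Hecke algebras over $\kk$}
Let $I=\{0,1\}$ and $\de=\alpha_0+\alpha_1$. For $\beta=n_0\alpha_0+n_1\alpha_1$ and $n=n_0+n_1$, let $I^\beta\subseteq I^n$ be the set of words with $n_0$ letters $0$ and $n_1$ letters $1$.

The $\kk$-algebra $\cR_\beta$ is generated by orthogonal idempotents $e(\bi)$, $\bi\in I^\beta$, with sum $1$, and by $y_1,\dots,y_n,\psi_1,\dots,\psi_{n-1}$. The relations are:
\begin{gather}
y_re(\bi)=e(\bi)y_r,\qquad \psi_re(\bi)=e(s_r\bi)\psi_r,\tag{R1}\\
y_ry_s=zy_sy_r\ \ (r\ne s),\qquad \psi_ry_s=zy_s\psi_r\ \ (s\ne r,r+1),\tag{R2}\\
(\psi_ry_{r+1}+zy_r\psi_r)e(\bi)=(y_{r+1}\psi_r+z\psi_ry_r)e(\bi)=\de_{i_r,i_{r+1}}e(\bi),\tag{R3}\\
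\psi_r^2e(\bi)=\begin{cases}0&\text{if }i_r=i_{r+1},\\ Q_{r,r+1}e(\bi)&\text{otherwise},\end{cases}\tag{R4}\\
\psi_r\psi_s=z\psi_s\psi_r\qquad(|r-s|>1),\tag{R5}\\
(\psi_r\psi_{r+1}\psi_r+\psi_{r+1}\psi_r\psi_{r+1})e(\bi)=\begin{cases}B_re(\bi)&\text{if }i_r=i_{r+2}\ne i_{r+1},\\0&\text{otherwise},\end{cases}\tag{R6}\\
y_1=0,\qquad e(\bi)=0\ \text{ if }i_1=1,\tag{R7}
\end{gather}
where
\[
Q_{r,s}:=\tau+(y_r+y_s)^2=\tau+y_r^2+y_s^2+\eps y_ry_s,\qquad B_r:=y_r+\eps y_{r+1}+zy_{r+2}.
\]
We grade $\cR_\beta$ by $\deg y_r=1$, and $\deg\psi_re(\bi)=-1$ or $1$ according as $i_r=i_{r+1}$ or not. Homogeneous elements $a,b$ supported on disjoint sets of strands satisfy $ab=z^{\deg a\deg b}ba$. The usual straightening argument shows that the elements $\psi_wy_1^{k_1}\cdots y_n^{k_n}e(\bi)$ span $\cR_\beta$, so the grading is bounded below.

The reduction $\bar\cR_\beta$ is the usual level one cyclotomic quiver Hecke algebra of type $A_1^{(1)}$, with degrees halved. By \cite{BK1,R}, it is isomorphic to the block of $\F\Si_n$ with residue content $\beta$, compatibly with the embeddings $\Si_n\le\Si_{n+1}$. If there is no such block, then $\bar\cR_\beta=0$ and hence $\cR_\beta=0$. We identify $\rho_m$ with its content, and put $\beta(m,d):=\rho_m+d\de$.

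\subsection{Divided powers}\label{SSDiv}
Consider $k$ adjacent strands of the same colour, numbered $1,\dots,k$. Let $\Delta_k$ be the product of the $\psi_r$ along a reduced word for the longest element of $\Si_k$. Up to a power of $z$ it is independent of the word, so $\psi_r\Delta_k=\Delta_k\psi_r=0$ for $1\le r<k$.

Moving dots to the left gives $\Delta_k\,y_2y_3^2\cdots y_k^{k-1}\Delta_k=u\Delta_k$ with $u\in R$. We have $\bar u=1$ by the classical nil-Hecke calculation. So $p_k:=u^{-1}y_2y_3^2\cdots y_k^{k-1}$ satisfies $\Delta_kp_k\Delta_k=\Delta_k$. Thus $\Delta_kp_k$ and $p_k\Delta_k$ are idempotents of degree $0$.

\subsection{An upper bound for $\zT(d)$}
Let $V=\F^d$, and write $\Gamma^k$ for symmetric tensors. Then $\bar S=\Gamma^d\End V$, and $\xi^{(j)}\bar S\xi^{(j)}$ contains $\F\Si_j\otimes\bar L_j$. If $U\subseteq V$ is spanned by the last $d-j$ basis vectors, then $\bar L_j=\Gamma^{d-j}\End U$ and
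\[
\bar S\xi^{(j)}=V^{\otimes j}\otimes\Gamma^{d-j}\Hom(U,V),\qquad \xi^{(j)}\bar S=(V^*)^{\otimes j}\otimes\Gamma^{d-j}\Hom(V,U).
\]
These bimodules give the Morita equivalence between $\Gamma^{d-j}\End V$ and $\Gamma^{d-j}\End U$ of \cite[\S6.5]{G}, so composition yields
\begin{equation}\label{EInd}
\bar S\xi^{(j)}\otimes_{\bar L_j}\xi^{(j)}\bar S\cong(\End V)^{\otimes j}\otimes\Gamma^{d-j}\End V .
\end{equation}
Tensoring over $\F\Si_j\otimes\bar L_j$ instead gives $\Sym^j\End V\otimes\Gamma^{d-j}\End V$, which has dimension $\mathsf r_j$.

\begin{Lemma}\label{LBound}
We have $\dim\bar\zT(d)^j\le\mathsf r_j$ for all $j$.
\end{Lemma}

\begin{proof}
For $1\le l\le j\le d$ put $c_l:=wcw^{-1}\in\xi^{(j)}\bar\zT(d)\xi^{(j)}$, where $w\in\Si_j$ and $w(1)=l$. By (T1), $c_l$ is independent of $w$ and commutes with $\bar L_j$. By (T2) and (T3), the $c_l$ have square zero and commute with each other. So $\bc_j:=c_1\cdots c_j$ commutes with $\F\Si_j\otimes\bar L_j$, and $\dim\bar S\bc_j\bar S\le\mathsf r_j$. By induction on $j$, it now suffices to prove $c\bar S\bc_j\subseteq\bar S\bc_{j+1}\bar S$, where $\bc_{d+1}:=0$.

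Let $\xi_A\in\xi^{(1)}\bar S\xi^{(j)}$ be the standard basis element labelled by a matrix $A$ of non-negative integers. The first row of $A$ has just one non-zero entry. It equals $1$ and lies in column $l$, say.

If $l\le j$, then $\xi_A\in\bar L_1w$ for some $w\in\Si_j$ with $w(l)=1$. So $c\xi_A\bc_j\in\bar L_1wc_l\bc_j=0$.

If $l>j$, we split the columns after the $j$th into their non-zero entries, putting the entry $(1,l)$ first. This writes $\xi_A=\xi_{A'}s$, where $s\in\bar L_j$, $\xi_{A'}\in\xi^{(1)}\bar S\xi^{(j+1)}$, and $A'$ has an entry $1$ in position $(1,j+1)$. Then $\xi_{A'}\in\bar L_1w$ for some $w\in\Si_{j+1}$ with $w(j+1)=1$. So $c\xi_A\bc_j\in\bar L_1w\bc_{j+1}s$.
\end{proof}

\section{A homogeneous presentation}\label{SIso}

Fix $\beta=\beta(m,d)=n_0\alpha_0+n_1\alpha_1$. The goal of this section is:

\begin{Theorem}\label{TIso}
There is an isomorphism of $R$-superalgebras $\cR_\beta/(\tau-\theta)\cong\cB^{m,d}$.
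\end{Theorem}

Until the end of its proof we put $\tau=\theta$.

\subsection{The affine Hecke algebra}
Let $\cH$ be the $R$-superalgebra with odd generators $t_1,\dots,t_{n-1},x_1,\dots,x_n$ and relations \eqref{EGroup} together with
\[
x_rx_s=zx_sx_r\ \ (r\ne s),\quad t_rx_s=zx_st_r\ \ (s\ne r,r+1),\quad x_{r+1}t_r-zt_rx_r=\theta.
\]

\begin{Lemma}
The elements $x_1^{k_1}\cdots x_n^{k_n}t_w$ form an $R$-basis of $\cH$. There is a homomorphism $\cH\to\F\tilde\Si_n$ with $t_r\mapsto t_r$ and $x_1\mapsto0$.
\end{Lemma}

\begin{proof}
It suffices to prove this over $\Z[z]/(z^2-1)$. The given elements clearly span, so both assertions may be checked over $\mathbb C$ at $z=\pm1$. For $z=1$ they are standard facts on the degenerate affine Hecke algebra \cite[Chapter 3]{K0}. For $z=-1$ they are in \cite[\S3.3]{W}; if $\theta=-1$, first multiply all generators by $\sqrt{-1}$.
\end{proof}

Let $P$ be the subalgebra generated by the $x_l$, and put
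\begin{gather*}
u_l:=x_l^2,\qquad a_r:=zx_r+x_{r+1},\qquad b_r:=x_r+x_{r+1},\\
D_r:=u_r+u_{r+1},\qquad N_r:=a_r^2=D_r+\eps x_rx_{r+1}.
\end{gather*}
The $u_l$ and the elements of $\eps P$ are central in $P$. The relations give
\[
t_ru_r=u_{r+1}t_r+\theta a_r,\qquad t_ru_{r+1}=u_rt_r+\theta a_r,\qquad t_ra_r=a_rt_r.
\]
So $Z:=\F[u_1,\dots,u_n]^{\Si_n}$ is central in $\cH$, and $\phi_r:=\theta D_rt_r+a_r$ satisfies
\begin{equation}\label{EPhi}
\phi_rx_l=zx_{s_r(l)}\phi_r,\qquad \phi_r^2=\theta D_r^2+N_r=N_r(1+\theta N_r).
\end{equation}

Let $\hat Z$ be the completion of $Z$ at the orbit $I^\beta\subseteq\F^n$. Put $\hat\cH:=\hat Z\otimes_Z\cH$ and $\hat P:=\hat Z\otimes_ZP$. Then $\hat P=\bigoplus_{\bi\in I^\beta}\hat Pe(\bi)$ for even idempotents $e(\bi)$, and
\[
\hat Pe(\bi)/(\eps)=\F[[x_1+i_1,\dots,x_n+i_n]].
\]
Modulo $\eps$ the $x_l$ map to the Jucys--Murphy elements, so $\cB^{m,d}$ is a quotient of $\hat\cH$.

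Let $\cL\supseteq\hat\cH$ and $\cK\supseteq\hat P$ be obtained by inverting the non-zero elements of $\hat Z$. Say that $X\in\cL$ has \emph{type} $w\in\Si_n$ if $Xu_l=u_{w(l)}X$ for all $l$. A product $\phi_w$ along a reduced word is invertible of type $w$. It is a unit multiple of $t_w$ plus shorter terms. Hence $\cL=\bigoplus_w\cK\phi_w$, and \emph{the elements of type $w$ are exactly those of $\cK\phi_w$}. Comparing coefficients of $t_w$ shows that the $\phi_r$ satisfy the last two relations in \eqref{EGroup}.

\subsection{Dots and crossings}
For $i\in I$ choose $C_i(v)\in\F[[v+i]]$ with $C_i+vC_i^2=1$. This is possible by Hensel's Lemma; for $i=1$ we use $\F_4\subseteq\F$. In the commutative superalgebra $\F[[x+i,x'+i]]$, with $x,x'$ odd, put $b:=x+x'$ and
\[
g:=\big(1+bx\,C_i(xx')\big)^{-1},\qquad h:=x\,C_i(xx')\,g,\qquad \ka:=x\,\partial_xg/g .
\]
Then $g$ is even, $h$ is odd, and
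\begin{equation}\label{EG}
g=1+bh,\qquad g(x,x')g(x',x)=(1+b^2)^{-1}.
\end{equation}
The Euler derivation kills even elements, so also $\ka=x'\partial_{x'}g/g$. Taking the logarithmic derivative of the second equation in \eqref{EG} shows that $\ka$ is symmetric. The first equation gives $\ka\equiv xh\pmod b$.

We define $y_l\in\hat P$ by
\[
y_le(\bi):=x_l(1+\eps\ka_l)e(\bi),\qquad \ka_l:=\sum_{k<l,\ i_k=i_l}\ka(x_k,x_l).
\]
Then $y_1=x_1$, $y_l^2=u_l$ and $y_ly_k=zy_ky_l$ for $k\ne l$. Moreover $Q_{r,r+1}=\theta+N_r$.

If $i_r\ne i_{r+1}$, then $D_re(\bi)$ and $N_re(\bi)$ are units of $\hat Pe(\bi)$. We put
\[
\psi_re(\bi):=\begin{cases}\phi_re(\bi)&\text{if }(i_r,i_{r+1})=(0,1),\\ \theta N_r^{-1}\phi_re(\bi)&\text{if }(i_r,i_{r+1})=(1,0).\end{cases}
\]

If $i_r=i_{r+1}$, let $h_r\in\hat Pe(\bi)$ be an odd lift of $h(x_r,x_{r+1})$. Since $\ka\equiv xh\pmod b$, the series $h_rx_rx_{r+1}+x_r\ka_r+x_{r+1}\ka_{r+1}$ vanishes modulo $\eps$ at $x_r=x_{r+1}$. Write it as $b_rg'$ modulo $\eps$, with $g'$ even, and put
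\[
g_r:=1+h_ra_r+\eps g',\qquad \psi_re(\bi):=(\theta g_rt_r+h_r)e(\bi).
\]
Thus $g_r$ is an even lift of $g(x_r,x_{r+1})$. With $a_r':=zy_r+y_{r+1}$ we have $g_ra_r=a_r'+h_rD_r$, so
\begin{equation}\label{EPsi}
D_r\psi_re(\bi)=(g_r\phi_r+a_r')e(\bi).
\end{equation}

\begin{Lemma}\label{LDots}
The odd elements $y_l,\psi_r\in\hat\cH$ satisfy {\rm(R1)--(R3)}, and {\rm(R4)} for $i_r\ne i_{r+1}$.
\end{Lemma}

\begin{proof}
If $i_r\ne i_{r+1}$, then $s_r$ preserves the order of strands of equal colour. So $\phi_ry_le(\bi)=zy_{s_r(l)}\phi_re(\bi)$, and everything follows from \eqref{EPhi}.

Let $i_r=i_{r+1}$ and omit $e(\bi)$. Put $k_l:=\ka(x_r,x_{r+1})$ for $l\in\{r,r+1\}$, and $k_l:=0$ otherwise. Since $\ka$ is symmetric,
\[
\phi_ry_l=zy_{s_r(l)}(1+\eps k_l)\phi_r .
\]
Any even $f\in\hat P$ satisfies $fx_l=x_l(f+\eps x_l\partial_{x_l}\bar f)$, as one sees on monomials. So $g_ry_l=y_l(1+\eps k_l)g_r$. The two corrections cancel, giving $g_r\phi_ry_l=zy_{s_r(l)}g_r\phi_r$. Now use \eqref{EPsi} and the identities
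\[
a_r'y_{r+1}+zy_ra_r'=y_{r+1}a_r'+za_r'y_r=D_r,\qquad a_r'y_l=zy_la_r'\quad(l\ne r,r+1).\qedhere
\]
\end{proof}

\subsection{A polynomial module}

\begin{Lemma}\label{LModule}
There is an $\hat\cH$-supermodule $M=\bigoplus_{\bi\in I^\beta}\hat Pv_{\bi}$, with $\hat Pv_{\bi}$ free over $\hat Pe(\bi)$, having the following property. After changing the $\psi_r$ by odd multiples of $\eps$, Lemma~\ref{LDots} still holds and
\begin{equation}\label{EAct}
\psi_rv_{\bi}\doteq\begin{cases}0&\text{if }i_r=i_{r+1},\\ v_{s_r\bi}&\text{if }(i_r,i_{r+1})=(0,1),\\ Q_{r,r+1}v_{s_r\bi}&\text{if }(i_r,i_{r+1})=(1,0).\end{cases}
\end{equation}
\end{Lemma}

\begin{proof}
Let $\bi_0:=0^{n_0}1^{n_1}$ and $\cN:=e(\bi_0)\hat\cH e(\bi_0)$. Each $\psi_re(\bi)$ is a unit multiple of $t_re(\bi)$ plus an element of $\hat P$. So the $\psi_w$ form a $\hat P$-basis of $\hat\cH$. Hence $\cN$ has the basis $\psi_we(\bi_0)$ with $w\in\Si_{n_0}\times\Si_{n_1}$, and
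\[
\hat\cH e(\bi_0)=\bigoplus_w\phi_w\cN,
\]
where $w$ runs over the shortest representatives of $\Si_n/(\Si_{n_0}\times\Si_{n_1})$.

Work modulo $\eps$ on two adjacent strands of equal colour. By \eqref{EPsi},
\[
\varsigma_r:=1+b_r\psi_r=g(x_r,x_{r+1})\,b_r^{-1}\phi_r .
\]
By \eqref{EPhi}, \eqref{EG} and the braid relations for the $\phi_r$, these elements satisfy the Coxeter relations and permute the $x_l$. So $\bar\cN$ is a completed nil-Hecke algebra.

Let $\Delta$ be the product of the $\psi_r$ along a reduced word for the longest element of $\Si_{n_0}\times\Si_{n_1}$. Choose a monomial $p$ of degree equal to the length of this word with $\Delta p\Delta\equiv\Delta\pmod\eps$. Then $e:=(p\Delta)^2e(\bi_0)$ is an even idempotent, and $\bar\cN\bar e$ is free of rank one over $\hat Pe(\bi_0)/(\eps)$ on $\bar\Delta$. As $\cN e$ is $R$-free, it is free over $\hat Pe(\bi_0)$ on $v:=\Delta e$. Take $M:=\hat\cH e$ and $v_{w\bi_0}:=\phi_wv$, with $w$ a shortest representative. The last two lines of \eqref{EAct} follow from the relations between the $\phi_r$.

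Let $\bi=w\bi_0$ and $i_r=i_{r+1}$. Then $s_rw=ws_{r'}$ for some $r'\ne n_0$. Modulo $\eps$ we get $\varsigma_r\phi_w=\phi_w\varsigma_{r'}$, so $\psi_rv_{\bi}\equiv0$. Thus $\psi_rv_{\bi}=\eps fv_{\bi}$ with $f\in\hat P$ odd. Replace $\psi_re(\bi)$ by $(\psi_r+\eps f\varsigma_r)e(\bi)$. The new element kills $v_{\bi}$. It still satisfies (R1)--(R3), because $\eps\varsigma_ry_l=\eps y_{s_r(l)}\varsigma_r$.
\end{proof}

\subsection{The remaining relations}

\begin{Lemma}\label{LRest}
The elements of Lemma~\ref{LModule} satisfy {\rm(R4)--(R6)}.
\end{Lemma}

\begin{proof}
An element $X=Xe(\bi)$ of some type $w$ lies in $\cK\phi_we(\bi)$. So it is zero as soon as $Xv_{\bi}=0$. We apply this to the difference of the two sides of each relation, with the strands renumbered from $1$. For $i_1=i_2$, (R3) gives
\begin{equation}\label{EU}
\psi_1u_1=u_2\psi_1+a_1',\qquad \psi_1u_2=u_1\psi_1+a_1',\qquad \psi_1a_1'=a_1'\psi_1 .
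\end{equation}

By \eqref{EU}, if $i_1=i_2$ then $\psi_1^2e(\bi)$ has type $1$. It kills $v_{\bi}$, proving (R4).

Relation (R5) is clear if both crossings involve distinct colours. Otherwise, $(\psi_r\psi_s+z\psi_s\psi_r)e(\bi)$ has type $s_rs_s$ by \eqref{EU} and (R2), and both products kill $v_{\bi}$ by \eqref{EAct}.

For (R6), put $X:=(\psi_1\psi_2\psi_1+\psi_2\psi_1\psi_2)e(\bi)$ and $Y:=\de_{i_1,i_3}(\psi_1^2+\psi_2^2)e(\bi)$. Moving a dot through both products using (R2) and (R3), we get
\[
Xy_1+zy_3X=Y,\qquad Xy_2+zy_2X=0,\qquad Xy_3+zy_1X=zY.
\]
If $i_1=i_3\ne i_2$, then $Y=(u_1+u_3+\eps y_1y_2+\eps y_2y_3)e(\bi)$, and $B_1e(\bi)$ satisfies the same three equations as $X$. Otherwise $Y=0$. In all cases the difference of the two sides of (R6) has type $(1,3)$. It remains to evaluate it on $v_{\bi}$.

For the words $000$, $111$, $001$ and $011$, both products kill $v_{\bi}$ by \eqref{EAct}. For $110$ we have $\psi_1v_{110}=0$ and
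\[
\psi_2\psi_1\psi_2v_{110}\doteq\psi_2Q_{1,2}Q_{1,3}v_{011}=0.
\]
Indeed, $Q_{1,2}Q_{1,3}$ is a polynomial in the $u_l$ symmetric in $u_2,u_3$, plus $\eps$ times a polynomial symmetric in $y_2,y_3$. So it commutes with $\psi_2e(011)$. The word $100$ is treated in the same way.

For $010$ we have $\psi_1\psi_2\psi_1v_{010}=0$ and $v_{010}\doteq v':=\psi_2v_{001}$. Moreover
\[
\psi_2\psi_1\psi_2v'=\psi_2\psi_1Q_{2,3}v_{001}=\psi_2(zy_1+y_2+\eps y_3)v_{001}=B_1v'.
\]
For $101$ we have $\psi_2\psi_1\psi_2v_{101}=0$ and $v_{101}\doteq v'':=\psi_1v_{011}$. Moreover
\[
\psi_1\psi_2\psi_1v''=\psi_1\psi_2Q_{1,2}v_{011}=\psi_1(\eps y_1+zy_2+y_3)v_{011}=B_1v''.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TIso}]
In $\cB^{m,d}$ we have $y_1=x_1=0$. Also $e(\bi)=0$ if $i_1=1$, since then $x_1e(\bi)$ is a unit of $\hat Pe(\bi)$. So Lemmas~\ref{LDots}--\ref{LRest} give a superalgebra homomorphism $\cR_\beta/(\tau-\theta)\to\cB^{m,d}$. Modulo $\eps$, its image contains the $e(\bi)$ and the $x_l$, hence the $t_r$. So it is surjective.

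The substitution $y_re(\bi)\mapsto(y_r+i_r)e(\bi)$ identifies $\cR_\beta/(\eps,\tau-1)$ with $\bar\cR_\beta$. Therefore
\[
\dim\cR_\beta/(\tau-\theta)\le2\dim\bar\cR_\beta=\dim\cB^{m,d},
\]
and the homomorphism is bijective.
\end{proof}

\begin{Corollary}\label{CFree}
Each $\cR_\beta$ is a graded free $\kk$-module of finite rank.
\end{Corollary}

\begin{proof}
Lifting a homogeneous basis of $\bar\cR_\beta$ gives a surjection onto $\cR_\beta$ from a graded free module. By Theorem~\ref{TIso} for $\theta=1$ and a dimension count, it becomes bijective at $\tau=1$. A homogeneous element of a graded free $\kk$-module which vanishes at $\tau=1$ is zero. So the kernel is zero.
\end{proof}

\section{Imaginary Schur--Weyl duality}\label{SRoCK}

Fix $d\ge1$ and $m\ge d-1$, and write $\rho:=\rho_m$ and $\cR:=\cR_{\rho+d\de}$. Let $i$ be the residue of the addable nodes of $\rho$, and let $j$ be the other residue. We renumber strands so that the last $2d$ have numbers $1,\dots,2d$.

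For $0\le k<d$, the content $\rho+k\de+\alpha_j$ has weight $k-m-1<0$. So $\cR_{\rho+k\de+\alpha_j}=0$. Consequently,
\begin{equation}\label{ECusp}
\text{$e(\bi)=0$ in $\cR$ if an initial segment of $\bi$ has content $\rho+k\de+\alpha_j$.}
\end{equation}

\subsection{Gelfand--Graev idempotents}
The algebra $\bar\cR_\rho$ is a graded matrix algebra. Lift a primitive idempotent of degree $0$ in it to an idempotent $f\in\cR_\rho$ of degree $0$. For $\la\in\Lambda$, the \emph{Gelfand--Graev idempotent} $\ga^\la\in\cR$ has $f$ on the first $|\rho|$ strands. These are followed by strands of colours
\[
i^{\la_1}j^{\la_1}\cdots i^{\la_d}j^{\la_d},
\]
with the idempotent $\Delta_{\la_k}p_{\la_k}$ of \S\ref{SSDiv} on each of the groups $i^{\la_k}$ and $j^{\la_k}$.

Put $n(\la):=\sum_k\binom{\la_k}2$. We define
\[
X:=\bigoplus_{\la,\mu\in\Lambda}\ga^\la\cR\ga^\mu,
\]
regraded so that an element of $\ga^\la\cR\ga^\mu$ of degree $k$ gets degree $k+n(\la)-n(\mu)$. Write $\xi_\la\in X$ for $\ga^\la$ in the $(\la,\la)$ summand. By Corollary~\ref{CFree}, $X$ is graded free over $\kk$.

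\subsection{The elements $c_r$, $T_r$ and $m_\la$}
In $\xi_\om X\xi_\om$ put
\[
c_r:=(y_{2r-1}+y_{2r})\ga^\om,\qquad \si_r:=\psi_{2r}\psi_{2r-1}\psi_{2r+1}\psi_{2r}\ga^\om,\qquad T_r:=\si_r+\ga^\om .
\]

\begin{Lemma}\label{LThin}
These elements satisfy \eqref{EHC}, as well as $T_r^2=\eps T_r+z$ and $T_rT_s=T_sT_r$ for $|r-s|>1$. Moreover,
\begin{equation}\label{EMerge}
\psi_{2r-1}\psi_{2r+1}\psi_{2r}\,\si_r=\eps\,\psi_{2r-1}\psi_{2r+1}\psi_{2r}\ga^\om .
\end{equation}
\end{Lemma}

\begin{proof}
The relations between elements on disjoint strands are clear. For the others, renumber so that $r=1$ and omit $\ga^\om$. By \eqref{ECusp} we have $\psi_1\ga^\om=\psi_3\ga^\om=0$. So (R4) gives $c_1^2=\tau$, and (R6) gives $\psi_2\psi_1\psi_2=B_1$ and $\psi_2\psi_3\psi_2=B_2$.

The left side of \eqref{EMerge} is $\psi_1\psi_3Q_{2,3}\psi_1\psi_3\psi_2$, where $Q_{2,3}$ sits on the word $iijj$. The terms $\tau$, $y_2^2$ and $y_3^2$ of $Q_{2,3}$ each commute with $\psi_1$ or $\psi_3$, and so contribute zero. The last term contributes
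\[
\eps(\psi_1y_2\psi_1)(\psi_3y_3\psi_3)\psi_2=\eps\psi_1\psi_3\psi_2 .
\]
This proves \eqref{EMerge}. Multiplying by $\psi_2$ gives $\si_1^2=\eps\si_1$, which is the quadratic relation for $T_1$.

Finally, (R2) and (R3) give
\begin{align*}
\si_1y_1&=y_3\si_1+z\psi_2\psi_3\psi_2=y_3\si_1+zy_2+\eps y_3+y_4,\\
\si_1y_2&=y_4\si_1+\psi_2\psi_1\psi_2=y_4\si_1+y_1+\eps y_2+zy_3 .
\end{align*}
The sum of these equations is $\si_1c_1=c_2\si_1+c_1+c_2$, that is, $T_1c_1=c_2T_1$.
\end{proof}

Let $\chi_k$ be the shortest permutation taking $(ij)^k$ to $i^kj^k$. Let $m_k$ be $\psi_{\chi_k}$ multiplied on the left by $\Delta_k$ on each of the groups $i^k$ and $j^k$. Place $m_{\la_1},\dots,m_{\la_d}$ side by side and multiply by $\ga^\om$ on the right. This defines $m_\la\in\xi_\la X\xi_\om$. It has degree $-n(\la)$ in $\cR$, hence degree $0$ in $X$.

\begin{Lemma}\label{LM}
If $s_r\in\Si_\la$, then $m_\la T_r=zm_\la$.
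\end{Lemma}

\begin{proof}
We may consider one factor $m_k$, with $r<k$. Write $\chi_k=\chi's_{2r}$ with lengths adding. Then
\[
s_rs_{k+r}\chi'=\chi's_{2r-1}s_{2r+1},
\]
again with lengths adding. In a reduced diagram for this permutation, two strands of equal colour cross only if they are adjacent at the bottom. So no braid move between its reduced words involves the error term of (R6).

The product of the two factors $\Delta_k$ ends in $\psi_r\psi_{k+r}$, up to a power of $z$. It follows that $m_k$ is a left multiple of $\psi_{2r-1}\psi_{2r+1}\psi_{2r}$. By \eqref{EMerge} we get $m_\la\si_r=\eps m_\la$.
\end{proof}

\subsection{Reduction modulo $\m$}
Let $W:=\F[c_1,\dots,c_d]/(c_1^2,\dots,c_d^2)\rtimes\Si_d$, with $\deg c_r=1$. We need the following case of the theorem of Evseev and Kleshchev \cite[\S\S7--8]{EK2}. It is their case $e=2$, with scalars extended to $\F$ and degrees halved.

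\begin{Theorem}\label{TEK}
The following hold.
\begin{enumerate}
\item[(i)] The $\ga^\la$ generate $\bar\cR$ as a two-sided ideal.
\item[(ii)] There is an isomorphism $W\cong\xi_\om\bar X\xi_\om$ with $s_r\mapsto T_r$ and $c_r\mapsto c_r$.
\item[(iii)] There are isomorphisms of graded right $W$-modules $\ttx_\la W\cong\xi_\la\bar X\xi_\om$ with $\ttx_\la\mapsto m_\la$.
\item[(iv)] $\bar X$ is the Turner double. It is non-negatively graded, generated in degrees $0$ and $1$, and $\dim\bar X^k=\mathsf r_k$. Its action on $\bar X\xi_\om$ identifies $\bar X^0$ with $\bar S$.
\end{enumerate}
\end{Theorem}

In \cite{EK2}, the module in (iii) is generated by an element of the parabolic subalgebra for $\la\de$. The relevant part of that subalgebra consists of right multiples of $m_\la$ by polynomials in the dots. So $m_\la$ can be taken as the generator.

By (iv), $X$ is non-negatively graded. As $\deg\tau=2$, the components $X^0$ and $X^1$ are free $R$-modules with reductions $\bar X^0$ and $\bar X^1$.

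\subsection{The degree zero component}

\begin{Lemma}\label{LBraid}
The elements $T_r\in X$ satisfy the braid relations.
\end{Lemma}

\begin{proof}
To simplify notation take $r=1$, and put $E:=T_1T_2T_1+T_2T_1T_2$. By Theorem~\ref{TEK}(ii), $E=\eps h$ for a unique $h\in\F\Si_d$.

By \eqref{EHC} we have $Ec_1=c_3E$ and $Ec_l=c_lE$ for $l>3$. Since $T_r+\eps=zT_r^{-1}$, we also have $(T_r+\eps)c_{r+1}=c_r(T_r+\eps)$. Replacing each $T_r$ by $T_r+\eps$ adds $\eps(T_1T_2+T_2T_1+1)$ to both terms of $E$, and so leaves $E$ unchanged. Hence $Ec_3=c_1E$.

The element $h$ satisfies the same equations in $W$. So $h$ is a scalar multiple of the transposition $(1,3)$. For $\la=(d,0,\dots,0)$, Lemma~\ref{LM} gives $m_\la E=0$, and hence $\bar m_\la h=0$. As $\bar m_\la(1,3)=\bar m_\la\ne0$, we get $h=0$.
\end{proof}

\begin{Theorem}[Imaginary Schur--Weyl duality]\label{TSW}
There are isomorphisms
\[
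H_d\cong\xi_\om X^0\xi_\om,\qquad \ttx_\la H_d\cong\xi_\la X^0\xi_\om,\qquad X^0\cong S_z(d,d).
\]
The first sends $T_r$ to $T_r$, the second sends $\ttx_\la$ to $m_\la$, and the third is given by the action of $X^0$ on $X^0\xi_\om$.
\end{Theorem}

\begin{proof}
The first map exists by Lemmas~\ref{LThin} and \ref{LBraid}. The module $\ttx_\la H_d$ is induced from the character $T_r\mapsto z$ of the parabolic subalgebra for $\la$. So the second map exists by Lemma~\ref{LM}. Both are maps of free $R$-modules, and they are bijective modulo $\eps$ by Theorem~\ref{TEK}(ii),(iii). So they are bijective. This defines the third map, which is bijective in the same way by Theorem~\ref{TEK}(iv).
\end{proof}

We identify $X^0$ with $S$ from now on.

\subsection{The Clifford generator}
Define
\[
c:=\sum_{\la_1=1}z^{n(\la)}(y_1+y_2)\xi_\la\in X^1 .
\]
If $\la_1=1$, then $m_\la$ is supported away from the strands $1$ and $2$ and has degree $-n(\la)$ in $\cR$. So
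\begin{equation}\label{ECM}
c\,m_\la=m_\la c_1\qquad(\la_1=1).
\end{equation}

\begin{Lemma}\label{LDegOne}
We have $\bar X^1=\bar Sc\bar S$. If $x\in X^1\xi_\mu$ and $xm_\mu=0$, then $x=0$.
\end{Lemma}

\begin{proof}
By Theorem~\ref{TEK}(iii), $\bar X$ acts on $\bigoplus_\la\ttx_\la W=(V\otimes\mathsf Z)^{\otimes d}$, where $\mathsf Z=\F[\mathsf c]/(\mathsf c^2)$. The algebra of $W$-endomorphisms of this module is $\Gamma^d(\End V\otimes\mathsf Z)$. Its component of degree $1$ is $\End V\otimes\Gamma^{d-1}\End V$.

By \eqref{ECM}, $c$ acts as the element which corresponds to $\xi^{(1)}\otimes\xi^{(1)}$ under the isomorphism \eqref{EInd}. So $\bar Sc\bar S$ maps onto this component. The component has dimension $\mathsf r_1=\dim\bar X^1$. Hence $\bar X^1=\bar Sc\bar S$, and $\bar X^1$ acts faithfully.

As $m_\mu$ generates $\xi_\mu\bar X\xi_\om$, the map $X^1\xi_\mu\to X^1\xi_\om$, $x\mapsto xm_\mu$, is injective modulo $\eps$. So it is injective.
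\end{proof}

\begin{Theorem}\label{TMain}
There is an isomorphism of graded $\kk$-algebras $\zT(d)\cong X$ which is the identity on $S$ and sends $c$ to $c$.
\end{Theorem}

\begin{proof}
We first check the relations. For (T1), let $s\in\xi_\la L_1\xi_\mu$ with $\la_1=\mu_1=1$. Then $sm_\mu=m_\la h$, where $h$ lies in the subalgebra generated by $T_2,\dots,T_{d-1}$. This $h$ commutes with $c_1$. By \eqref{ECM},
\[
(cs+sc)m_\mu=m_\la(c_1h+hc_1)=0.
\]
So $cs=sc$ by Lemma~\ref{LDegOne}.

If $\la_1=1$, then $\psi_1\ga^\la=0$ by \eqref{ECusp}. So (R4) gives (T2).

For (T3), let $\la_1=\la_2=1$. The element $(\psi_2\psi_1\psi_3\psi_2+1)\xi_\la\in X^0$ sends $m_\la$ to $m_\la T_1$, so it equals $T\xi_\la$. The computation of Lemma~\ref{LThin} uses only the strands $1,\dots,4$ and \eqref{ECusp}. It therefore gives
\[
TcT^{-1}\xi_\la=z^{n(\la)}(y_3+y_4)\xi_\la ,
\]
and (T3) follows from (R2).

We obtain a graded homomorphism $\zT(d)\to X$. Modulo $\m$ it is surjective by Lemma~\ref{LDegOne} and Theorem~\ref{TEK}(iv). It is then bijective modulo $\m$, by Lemma~\ref{LBound} and $\dim\bar X^k=\mathsf r_k$. Since $X$ is free over $\kk$, the homomorphism is bijective.
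\end{proof}

\subsection{Proofs of Theorems~\ref{TA} and \ref{TC}}\label{SSProofs}

\begin{proof}[Proof of Theorem~\ref{TC}]
Parts (i) and (ii) follow from Theorems~\ref{TMain}, \ref{TEK}(iv) and \ref{TSW}. The algebra presented in (iii) is spanned by the elements $c_1^{k_1}\cdots c_d^{k_d}T_w$ with $k_r\in\{0,1\}$. It maps to $\xi_\om X\xi_\om$ by Lemmas~\ref{LThin} and \ref{LBraid}. By Theorem~\ref{TEK}(ii) and Nakayama's Lemma, these elements map to a basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TA}]
By Theorem~\ref{TEK}(i) and Nakayama's Lemma, the $\ga^\la$ generate $\cR$ as a two-sided ideal. So $\cR$ is graded Morita equivalent over $\kk$ to $X\cong\zT(d)$. Specialize $\tau$ to $\theta$ and reduce degrees modulo $2$. By Theorem~\ref{TIso}, this gives a Morita superequivalence between $\cB^{m,d}$ and $\zT_\theta(d)$.

The block $\cB^{m,d}$ contains an odd unit, namely the image of $t_1$. So its supermodules, with even homomorphisms, are equivalent to $\cB^{m,d}_\0$-modules. Supermodules over $\zT_\theta(d)$ are the same as modules over $\zT^\natural_\theta(d)$. This gives the second assertion.
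\end{proof}

\section{Arbitrary blocks}\label{SDer}

To pass from RoCK blocks to all blocks, we lift the Rickard complexes of \cite{CR} to $\kk$.

\subsection{The complex $\Theta$}
Let $m\ge0$ be arbitrary, and let $i$ be the residue of the addable nodes of $\rho_m$. Put $l:=m+1$ and $\beta:=\beta(m,d)$, so that $\beta(m+1,d)=\beta+l\alpha_i$. Write
\[
A:=\cR_\beta,\qquad A':=\cR_{\beta+l\alpha_i},\qquad A_r:=\cR_{\beta-r\alpha_i}.
\]
In $A$ and $A'$, let $\Delta_k$ be placed on the last $k$ strands, all coloured $i$. Define graded $(A',A)$-bimodules
\[
\Theta^{-r}:=A'\Delta_{l+r}\otimes_{A_r}\Delta_rA\qquad(r\ge0).
\]
Only finitely many of them are non-zero. We have $A'\Delta_{l+r}\subseteq A'\Delta_{l+r-1}$ and $\Delta_rA\subseteq\Delta_{r-1}A$. So there are bimodule maps $\Theta^{-r}\to\Theta^{-r+1}$, $a\otimes b\mapsto a\otimes b$.

Two consecutive maps compose to zero. Indeed, let $\psi$ be the crossing of the first two of the strands involved in $\Delta_r$. Then $\Delta_{l+r}\in A'\Delta_{l+r-2}\psi$ and $\Delta_r\in\psi\Delta_{r-2}A$. Over $A_{r-2}$ we can move $\psi$ across the tensor sign, and $\psi^2=0$.

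\begin{Proposition}\label{PDer}
The complex $\Theta/(\tau-\theta)$ induces a derived equivalence between $\cB^{m,d}$ and $\cB^{m+1,d}$, both for modules and for supermodules.
\end{Proposition}

\begin{proof}
By \S\ref{SSDiv}, $A'\Delta_{l+r}$ and $\Delta_rA$ are cut out by idempotents of degree $0$ which commute with $A_r$. So they are $\kk$-free by Corollary~\ref{CFree}, and their formation commutes with reduction. Their reductions are projective over $\bar A_r$, since $\F\Si_n$ is free over its subgroup algebras. Lifting projective covers and using Nakayama's Lemma, we see that they are projective over $A_r$. Thus each $\Theta^{-r}$ is finitely generated projective on both sides.

Under the isomorphism of \cite{BK1}, on strands of equal colour we have
\[
1+s_r=\psi_r(1+y_r+y_{r+1})=(1+y_r+y_{r+1})\psi_r .
\]
In the completed nil-Hecke algebra on $k$ strands, each of $\sum_{w\in\Si_k}w$ and $\Delta_k$ therefore generates the common left annihilator of the $\psi_r$ as a left ideal, and similarly on the right. So $\bar\Theta$ is the Rickard complex of \cite[\S6.1]{CR}: its terms are composites of divided powers of $i$-induction and $i$-restriction, and its differential is the counit. By \cite[Theorem 6.4 and \S7.1]{CR}, it induces a derived equivalence between $\bar A$ and $\bar A'$.

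Consider the natural maps $A\to\Hom_{A'}(\Theta,\Theta)$ and $A'\to\Hom_{A^{\rm op}}(\Theta,\Theta)$. Their cones are bounded complexes of graded free $\kk$-modules of finite rank. They are exact modulo $\m$, hence contractible, and so they remain exact at $\tau=\theta$. By Theorem~\ref{TIso}, $\Theta/(\tau-\theta)$ is a two-sided tilting complex for the two blocks. It and its dual are complexes of superbimodules, which gives the assertion for supermodules.
\end{proof}

\subsection{Proof of Theorem~\ref{TB}}
Applying Proposition~\ref{PDer} repeatedly, we may increase $m$ until $m\ge d-1$. Theorem~\ref{TA} then gives the first assertion. The second follows by using supermodules, which are the modules over $\cB^{m,d}_\0$ and $\zT^\natural_\theta(d)$ respectively.\qed

\end{document}
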